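\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\title[Optimal exponents for the Monge--Amp\`ere equation]
{On the optimal H\"older and Sobolev exponents for the Monge--Amp\`ere
equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study convex solutions of $\lambda\le\det D^2u\le\Lambda$ in the plane,
with no regularity assumption on the right-hand side. Let
$\kappa=\sqrt{\Lambda/\lambda}$. We prove that $Du$ is locally H\"older
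continuous with exponent $\arctan\kappa^{-1/2}/\arctan\kappa^{1/2}$, and that
$D^2u$ is locally in weak $L_p$ with $p=(\kappa+1)/(\kappa-1)$. We then show
that both exponents are optimal for every $\kappa>1$. As applications, we
obtain the optimal interior regularity of planar transport maps onto convex
domains, and regularity of convex surfaces with pinched Gauss curvature.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper concerns convex functions of two variables which satisfy
\begin{equation}\label{MA}
\lambda\le\det D^2u\le\Lambda,
\end{equation}
where $0<\lambda<\Lambda$ are constants. Solutions are understood in the sense
of Alexandrov: $\lambda|E|\le|\partial u(E)|\le\Lambda|E|$ for every Borel
subset $E$ of the domain. Thus the right-hand side of the Monge--Amp\`ere
equation is merely measurable. This is the situation in optimal transport
between densities bounded from above and below, and in the theory of convex
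surfaces with pinched curvature.

The regularity theory of \eqref{MA} has a long history. Alexandrov \cite{Al42}
showed that in the plane solutions are strictly convex and continuously
differentiable, and Heinz \cite{He59} obtained a H\"older estimate of the
gradient; see also \cite{Sc90}. Caffarelli \cite{Ca91} proved the
$C^{1,\alpha}$ estimate for strictly convex solutions in any dimension, and
Forzani and Maldonado \cite{FM04} later gave a proof with an explicit exponent.

Second derivatives are more delicate. Caffarelli \cite{Ca90} established the
$W^2_p$-estimate for any finite $p$ when $\Lambda/\lambda$ is close to $1$,
depending on $p$. For an arbitrary ratio, the $W^2_1$-regularity was proved by
De Philippis and Figalli \cite{DF13}. It was improved to $W^2_{1+\varepsilon}$
by De Philippis, Figalli, and Savin \cite{DFS13} and by Schmidt \cite{Sch13}. A
different proof in the plane was found by De Philippis, Guerra, and Tione
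\cite{DGT}. On the other hand, the examples of Wang \cite{Wa95} show that
$\alpha$ and $\varepsilon$ must tend to zero as $\Lambda/\lambda\to\infty$.

For linear equations in divergence form in the plane, the corresponding
exponents are known exactly. The H\"older exponent was found by Piccinini and
Spagnolo \cite{PS72}, and the integrability exponent comes from Astala's
theorem \cite{As94}; see \cite{Fa03,AFS08}. For \eqref{MA}, to the best of our
knowledge, the following question has not been answered for any value of
$\Lambda/\lambda$: {\em what are the optimal exponents in the $C^{1,\alpha}$
and $W^2_p$ estimates?}

We answer it completely in the plane, including the endpoints. Throughout the
paper,
\begin{equation}\label{exp}
\kappa=\sqrt{\frac\Lambda\lambda},\qquad
\alpha=\frac{\arctan\kappa^{-1/2}}{\arctan\kappa^{1/2}},\qquad
p=\frac{\kappa+1}{\kappa-1}
 =\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda}.
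\end{equation}
Our results (Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3}) state that every
solution of \eqref{MA} satisfies
$$
Du\in C^{\alpha}_{\rm loc},\qquad D^2u\in L_{p,\infty,{\rm loc}},
$$
where $L_{p,\infty}$ is the weak $L_p$ space. Moreover, $\alpha$ cannot be
increased, and $L_{p,\infty}$ cannot be replaced with $L_p$. For instance, all
solutions are in $C^{1,1/2}_{\rm loc}$ if and only if $\Lambda\le9\lambda$, and
all solutions are in $W^2_{2,{\rm loc}}$ if and only if $\Lambda<9\lambda$. As
$\Lambda/\lambda\to\infty$, the two exponents degenerate at different rates:
$$
\alpha\sim\frac2\pi\Big(\frac\lambda\Lambda\Big)^{1/4},\qquad
p-1\sim2\Big(\frac\lambda\Lambda\Big)^{1/2}.
$$

We now outline the argument. Its starting point is the method used by Dong
\cite{Do13} for non-divergence form equations with coefficients measurable in
one direction. He changes a single variable and differentiates the equation, so
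that one derivative of the solution satisfies a divergence form equation. No
derivative of the rough coefficients enters the estimates, and the analysis is
completed by duality with the adjoint class of operators. As he points out,
the differentiation step has predecessors, among them the classical planar
argument in \cite{GT}.

For \eqref{MA} the appropriate change of one variable is
$z^1=D_1u$, $z^2=x^2$. This is the partial Legendre transform, a classical tool
in the plane \cite{Sc90,DS09}. It leads to a linear equation
$aD_1^2w+D_2^2w=0$ with $\lambda\le a\le\Lambda$. Since the only rough
coefficient multiplies $D_1^2$, the function $D_1w$ satisfies a divergence form
equation. We differentiate once more in the same direction, and find that
$$
\rho=D_1^2w=1/D_1^2u
$$
is a {\em positive} solution of the adjoint equation. Both estimates of $u$
then become lower bounds for $\rho$. The Sobolev estimate is a lower bound for
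its integral over an arbitrary set, and the H\"older estimate is a lower bound
for its integral over a horizontal segment.

Positive adjoint solutions were studied by Bauman \cite{Ba84} and by Fabes and
Stroock \cite{FS84}, but here we need the exact exponents. We obtain them by
duality. For segments, we test the equation with an explicit fundamental
solution of a Bellman operator; see \cite{ASS11} for the general theory of such
solutions. For arbitrary sets, we use a sharp form of Lin's Hessian estimate
\cite{Li86} for supersolutions in the plane. The exponent in that estimate was
conjectured by Armstrong, Silvestre, and Smart \cite{ASS12}, and the conjecture
was recently proved by Nascimento and Teixeira \cite{NT26}. The optimality of
$\alpha$ follows from an explicit solution with the anisotropic scaling of
Wang's examples. The optimality of $p$ follows from a staircase laminate, a
device introduced by Faraco \cite{Fa03}.

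Section \ref{sec2} contains the estimates for adjoint solutions. The regularity
theorems are stated and proved in Section \ref{sec3}, and the examples are
constructed in Section \ref{sec4}. Section \ref{sec5} is devoted to
applications. The Hessian estimate for supersolutions is proved in the
appendix.

\section{Some auxiliary estimates}\label{sec2}

We write $z=(z^1,z^2)$ for a point of $\bR^2$, $B_r(z)$ for the open disc of
radius $r$ centered at $z$, and $B_r=B_r(0)$. In this section $N$ denotes
positive constants depending only on $\kappa>1$. Let
$$
L=a(z)D_1^2+D_2^2,\qquad a\in C^\infty(\bar B_4),\qquad
\kappa^{-1}\le a\le\kappa .
$$
At each point, the ratio of the eigenvalues of the coefficient matrix
$\diag(a,1)$ is at most $\kappa$. By an {\em adjoint solution} we mean a
nonnegative function $\rho\in C^\infty(\bar B_4)$ such that
\begin{equation}\label{adj}
D_1^2(a\rho)+D_2^2\rho=0\quad\text{in }B_4.
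\end{equation}
Integration by parts gives
\begin{equation}\label{dual}
\int\rho\,L\psi\,dz=0
\end{equation}
for any $\psi\in C^{1,1}$ with compact support in $B_4$.

The first lemma is a version of the sharp planar Hessian estimate of
\cite{NT26}, and we claim no originality for it. Since we use it at the
critical exponent and with a boundary condition, a complete proof is given in
the appendix.

\begin{lemma}\label{lem1}
Let $\eta>0$. Suppose that $G\in C^2(\bar B_4)$ satisfies $LG\le0$ in $B_4$,
$G=0$ on $\partial B_4$, and $G(z)\le\eta(4-|z|)$ for $2\le|z|\le4$. Then
$$
|\{z\in B_4:LG(z)\le-1\}|\le N\eta^{2/(\kappa+1)}.
$$
\end{lemma}

By duality we deduce a lower bound on arbitrary sets.

\begin{proposition}\label{prop1}
For any adjoint solution $\rho$ and any measurable set $E\subset B_1$,
\begin{equation}\label{sets}
|E|^{(\kappa+1)/2}\int_{B_1}\rho\,dz\le N\int_E\rho\,dz .
\end{equation}
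\end{proposition}

\begin{proof}
We may assume that $E$ is compact and $|E|>0$. Take
$\chi\in C_0^\infty(B_1)$ and $\chi_1\in C_0^\infty(B_2)$ with
$1_E\le\chi\le1$ and $1_{B_1}\le\chi_1\le1$. Let
$G,G_1\in C^\infty(\bar B_4)$ be the solutions of
$$
LG=-\chi,\quad LG_1=-\chi_1\quad\text{in }B_4,\qquad
G=G_1=0\quad\text{on }\partial B_4 .
$$
Both are positive in $B_4$. Since $L(16-|z|^2)\le-2$, we have $G_1\le8$.

Let $m=\min_{\partial B_2}G$. In the annulus $1<|z|<4$ we have $LG=0$, so the
Krylov--Safonov Harnack inequality \cite[Chapter 9]{GT} gives $G\le Nm$ on
$\partial B_2$. Comparing with a multiple of $16-|z|^2$, we get
$G\le Nm(4-|z|)$ for $2\le|z|\le4$. Hence, by Lemma \ref{lem1},
\begin{equation}\label{eqm}
|E|^{(\kappa+1)/2}\le Nm .
\end{equation}

The maximum principle in $B_4\setminus B_2$ also gives $G\ge mG_1/8$ there.
Therefore $-D_\nu G\ge-mD_\nu G_1/8$ on $\partial B_4$, where $\nu$ is the
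outer unit normal. By \eqref{adj} and Green's formula,
$$
\int_{B_4}\rho\chi\,dz
=\int_{\partial B_4}\rho\,(a\nu_1^2+\nu_2^2)(-D_\nu G)\,dS,
$$
and the same identity holds for $\chi_1$ and $G_1$. Consequently,
$$
\int_{B_4}\rho\chi\,dz\ge\frac m8\int_{B_4}\rho\chi_1\,dz
\ge\frac m8\int_{B_1}\rho\,dz .
$$
We use \eqref{eqm} and then let $\chi$ decrease to $1_E$.
\end{proof}

For discs and segments there is a better bound, which uses the diagonal form of
$L$. Set
\begin{equation}\label{beta}
\varphi=\arctan\kappa^{-1/2}\in(0,\pi/4),\qquad
\beta=\frac{\pi}{2\varphi}=1+\frac1\alpha,\qquad\gamma=\beta-2>0,
\end{equation}
and introduce the complex-valued function
\begin{equation}\label{zeta}
\zeta(z)=\sqrt\kappa\,\max\{|z^1|,|z^2|\}+i\min\{|z^1|,|z^2|\}.
\end{equation}
For $z\ne0$ we have $0\le\arg\zeta\le\varphi$, and $\arg\zeta=\varphi$ exactly
on the diagonals $|z^1|=|z^2|$. Powers of $\zeta$ are taken in the principal
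branch.

\begin{lemma}\label{lem2}
The function $\Gamma=\Real\zeta^{-\gamma}$ is positive and homogeneous of
degree $-\gamma$. It belongs to $C^{1,1}_{\rm loc}(\bR^2\setminus\{0\})$ and
satisfies $L\Gamma\ge0$ almost everywhere in $B_4$.
\end{lemma}

\begin{proof}
Positivity follows from $\gamma\varphi<\pi/2$. In the sector $|z^2|<z^1$ we
have $\Gamma=\Real(\sqrt\kappa z^1+iz^2)^{-\gamma}$, which is smooth up to the
boundary of the sector away from the origin. The other three sectors are
obtained by reflections in the diagonals. On the ray $z^1=z^2>0$, the
derivatives taken from the first sector satisfy
$$
D_1\Gamma-D_2\Gamma=-\gamma\Real\big[(\sqrt\kappa-i)\zeta^{-\gamma-1}\big]=0,
$$
because the expression in brackets has argument $-(\gamma+2)\varphi=-\pi/2$.
Thus the normal derivative vanishes on the diagonals, and
$\Gamma\in C^{1,1}_{\rm loc}(\bR^2\setminus\{0\})$.

Let $P=\gamma(\gamma+1)\Real\zeta^{-\beta}$. Since $\beta\varphi=\pi/2$, we
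have $P\ge0$. When $|z^2|<|z^1|$, we have $D_1^2\Gamma=\kappa P$ and
$D_2^2\Gamma=-P$, so $L\Gamma=(a\kappa-1)P\ge0$. When $|z^1|<|z^2|$, the two
derivatives are interchanged, and $L\Gamma=(\kappa-a)P\ge0$.
\end{proof}

\begin{proposition}\label{prop2}
For any adjoint solution $\rho$ and any $h\in(0,1]$,
\begin{equation}\label{segm}
h^{1/\alpha}\int_{B_1}\rho\,dz\le N\int_{-h}^h\rho(s,0)\,ds .
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1.} We show that for $h\in(0,1]$,
\begin{equation}\label{discs}
h^{\beta}\int_{B_1}\rho\,dz\le N\int_{B_h}\rho\,dz .
\end{equation}
Let $m=\max_{\partial B_1}\Gamma$. Fix a smooth convex function $H$ on $\bR$
such that $H=0$ on $(-\infty,2m]$, $H''\ge1$ on $[3m,4m]$, and $H''=0$ on
$[5m,\infty)$. Then $H'\ge0$, and $H(\Gamma)$ vanishes outside $B_1$. The set
$E=\{3m\le\Gamma\le4m\}\subset B_1$ has positive measure depending only on
$\kappa$. On this set $|D\Gamma|\ge\gamma\Gamma/|z|\ge3\gamma m$ by
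homogeneity. Therefore, by Lemma \ref{lem2},
$$
L\big(H(\Gamma)\big)=H'(\Gamma)L\Gamma
+H''(\Gamma)\big(a(D_1\Gamma)^2+(D_2\Gamma)^2\big)\ge N^{-1}1_E
\quad\text{a.e.}
$$

Choose $h_0=h_0(\kappa)\in(0,1)$ such that $\Gamma>5m$ in
$B_{h_0}\setminus\{0\}$. It suffices to prove \eqref{discs} for $h\le h_0$.
Take $\chi\in C_0^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$, and put
$$
\psi(z)=\big(1-\chi(z/h)\big)H(\Gamma(z)).
$$
In $B_h\setminus\{0\}$ the function $H(\Gamma)$ is an affine function of
$\Gamma$. Hence $|D^2\psi|\le Nh^{-\gamma-2}$ in $B_h$, and
$$
L\psi\ge N^{-1}1_E-Nh^{-\beta}1_{B_h}.
$$
By \eqref{dual}, $\int_E\rho\le Nh^{-\beta}\int_{B_h}\rho$. Applying
Proposition \ref{prop1} to the fixed set $E$, we obtain \eqref{discs}.

{\it Step 2.} We show that for $h\in(0,1]$,
\begin{equation}\label{trace}
\int_{B_h}\rho\,dz\le Nh\int_{-3h}^{3h}\rho(s,0)\,ds .
\end{equation}
By scaling we may take $h=1$. Let $\hat z=(z^1,|z^2|+1)$, fix an integer
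$k\ge5(\kappa+2)$, and put $\psi=(9-|\hat z|^2)_+^k$. This function is
Lipschitz and supported in $B_3$. For $z^2\ne0$,
$$
L\psi=2k(9-|\hat z|^2)_+^{k-2}
\Big[2(k-1)\big(a(\hat z^1)^2+(\hat z^2)^2\big)-(a+1)(9-|\hat z|^2)\Big].
$$
Since $\hat z^2\ge1$, the bracket is at least $2(k-1)-9(\kappa+1)\ge1$. Also
$|\hat z|\le2$ in $B_1$. Thus $L\psi\ge1_{B_1}$ off the line $z^2=0$.
Integrating by parts in the two half planes and using \eqref{adj}, we get
$$
\int_{B_1}\rho\,dz\le\int_{\{z^2\ne0\}}\rho\,L\psi\,dz
=-2\int_{-3}^3\rho(s,0)D_2\psi(s,0+)\,ds\le N\int_{-3}^3\rho(s,0)\,ds .
$$

Finally, \eqref{discs} and \eqref{trace} with $h/3$ in place of $h$ give
\eqref{segm}, because $\beta-1=1/\alpha$.
\end{proof}

\section{Main theorems and proofs}\label{sec3}

Recall that $\alpha$ and $p$ are defined in \eqref{exp}. We begin with the
H\"older estimate.

\begin{theorem}\label{thm1}
Let $u$ be a convex solution of \eqref{MA} in $B_3\subset\bR^2$ with
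$|u|\le M$. Then
\begin{equation}\label{holder}
|Du(x)-Du(y)|\le N|x-y|^\alpha\qquad\text{for all }x,y\in B_1,
\end{equation}
where $N=N(\lambda,\Lambda,M)$.
\end{theorem}

The second theorem is the Sobolev estimate.

\begin{theorem}\label{thm2}
Let $u$ be a convex solution of \eqref{MA} in $B_3\subset\bR^2$ with
$|u|\le M$. Then $u\in W^2_q(B_1)$ for every $q\in[1,p)$, and
\begin{equation}\label{weak}
|\{x\in B_1:|D^2u(x)|>t\}|\le Nt^{-p}\qquad\text{for all }t>0,
\end{equation}
where $N=N(\lambda,\Lambda,M)$.
\end{theorem}

By translation and scaling, these give interior estimates in any open subset of
$\bR^2$.

We use the following classical facts; see \cite{Al42,Ca91} and the book
\cite{Fi17}.
\begin{enumerate}
\item[(a)] A convex solution of \eqref{MA} in a convex open subset of $\bR^2$
is strictly convex and continuously differentiable.
\item[(b)] A locally uniform limit of convex solutions of \eqref{MA} is a
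convex solution of \eqref{MA}.
\item[(c)] A convex solution $u$ of \eqref{MA} in $B_3$ is the uniform limit
on $\bar B_2$ of convex solutions $u_k\in C^\infty(\bar B_2)$ of \eqref{MA}.
\end{enumerate}
To obtain (c), let $f$ be the density of the Monge--Amp\`ere measure of $u$.
Solve $\det D^2u_k=f_k$ in $B_2$ by \cite{CNS84}, where $f_k$ and the boundary
values are mollifications of $f$ and $u$. The comparison principle and
Alexandrov's maximum principle give
$$
\sup_{B_2}|u_k-u|\le\sup_{\partial B_2}|u_k-u|+N\|f_k-f\|_{L_1(B_2)}^{1/2}\to0 .
$$

After multiplying $u$ by $(\lambda\Lambda)^{-1/4}$ and changing $M$
accordingly, we assume in the rest of this section that $\lambda=\kappa^{-1}$
and $\Lambda=\kappa$. The constants $N$ now depend on $\kappa$ and $M$. Let
$\cS$ be the set of convex solutions of \eqref{MA} in $B_2$ with $|u|\le M+1$.
This set is invariant under rotations. For $u\in\cS$, define
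$$
\Phi(x)=(D_1u(x),x^2).
$$
By (a), the map $\Phi$ is continuous and one-to-one in $B_2$.

\begin{lemma}\label{lem3}
There are constants $r>0$ and $\delta\in(0,1/2)$, depending only on $\kappa$
and $M$, such that for any $u\in\cS$ and $x_0\in\bar B_1$, with
$z_0=\Phi(x_0)$, we have
$$
B_{5r}(z_0)\subset\Phi(B_2),\qquad\Phi(B_\delta(x_0))\subset B_{r/2}(z_0).
$$
\end{lemma}

\begin{proof}
By (b), $\cS$ is compact with respect to locally uniform convergence. If convex
functions converge to a $C^1$ function, their gradients converge locally
uniformly. Thus, by (a), $\cS$ is compact in $C^1(\bar B_{3/2})$. In
particular, the gradients of its elements are equicontinuous in
$\bar B_{3/2}$. By compactness and strict convexity, there is
$c=c(\kappa,M)>0$ such that
$$
\pm\big(D_1u(x_0^1\pm1/4,x_0^2)-z_0^1\big)\ge2c
$$
for all $u\in\cS$ and $x_0\in\bar B_1$. By equicontinuity, there is
$r_1=r_1(\kappa,M)\in(0,1/4)$ such that
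$$
\pm\big(D_1u(x_0^1\pm1/4,s)-z_0^1\big)\ge c\quad\text{when }|s-x_0^2|<r_1 .
$$
The intermediate value theorem shows that $\Phi(B_2)$ contains the rectangle
$|z^1-z_0^1|<c$, $|z^2-z_0^2|<r_1$. We take $5r=\min\{c,r_1\}$, and then
choose $\delta$ by equicontinuity.
\end{proof}

The next lemma is the link with Section \ref{sec2}.

\begin{lemma}\label{lem4}
Let $u\in\cS$ be smooth. In the open set $\Phi(B_2)$, define
$$
a=(\det D^2u)\circ\Phi^{-1},\qquad\rho=\frac1{(D_1^2u)\circ\Phi^{-1}} .
$$
Then $a$ and $\rho$ are smooth, $\kappa^{-1}\le a\le\kappa$, $\rho>0$, and
$D_1^2(a\rho)+D_2^2\rho=0$. Moreover,
\begin{equation}\label{mass}
\int_E\rho\,dz=|\Phi^{-1}(E)|
\end{equation}
for any Borel set $E\subset\Phi(B_2)$. If $x$ and $x+he_1$ are in $B_2$, then
\begin{equation}\label{length}
\int_{D_1u(x)}^{D_1u(x+he_1)}\rho(s,x^2)\,ds=h .
\end{equation}
\end{lemma}

\begin{proof}
The Jacobian of $\Phi$ is $D_1^2u>0$. Hence $\Phi$ is a diffeomorphism onto an
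open set, and \eqref{mass} holds. For $z=\Phi(x)$, let $w(z)=z^1x^1-u(x)$. Then
$D_1w=x^1$ and $D_2w=-D_2u$. By the chain rule,
\begin{equation}\label{leg}
D_1^2w=\frac1{D_1^2u},\qquad D_2^2w=-\frac{\det D^2u}{D_1^2u}.
\end{equation}
Thus $aD_1^2w+D_2^2w=0$. Differentiating in $z^1$, we see that $v=D_1w$
satisfies the divergence form equation
$$
D_1(aD_1v)+D_2^2v=0 .
$$
A second differentiation in $z^1$ gives the equation for $\rho=D_1v$. Finally,
\eqref{length} follows from $\rho=D_1v$ and $v=x^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By (c), it suffices to prove \eqref{holder} for smooth $u\in\cS$. Let
$x_0\in\bar B_1$ and $0<h<\delta$. Put
$$
\sigma=D_1u(x_0+he_1)-D_1u(x_0),\qquad z_0=\Phi(x_0),\qquad
z_*=z_0+\frac\sigma2e_1 .
$$
By Lemma \ref{lem3}, we have $0<\sigma<r/2$,
$\bar B_{4r}(z_*)\subset\Phi(B_2)$, and
$\Phi(B_\delta(x_0))\subset B_r(z_*)$. It follows from \eqref{mass} that
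$\int_{B_r(z_*)}\rho\ge\pi\delta^2$. We apply Proposition \ref{prop2} to the
adjoint solution $\rho(z_*+r\,\cdot)$. Together with \eqref{length}, this gives
$$
h=\int_{-\sigma/2}^{\sigma/2}\rho(z_*+se_1)\,ds\ge N^{-1}\sigma^{1/\alpha}.
$$
Since $\cS$ is invariant under rotations, for any unit vector $e$ we obtain
$$
0\le e\cdot\big(Du(x_0+he)-Du(x_0)\big)\le Nh^\alpha .
$$
Let $\ell_{x_0}$ be the affine function tangent to $u$ at $x_0$. Integration in
$h$ yields
\begin{equation}\label{taylor}
0\le u(x)-\ell_{x_0}(x)\le N|x-x_0|^{1+\alpha}\quad
\text{for }x\in B_\delta(x_0).
\end{equation}

Now let $x,y\in B_1$ and $d=|x-y|$. If $d<\delta/2$, then \eqref{taylor} at the
points $x$ and $y$ gives $|\ell_x-\ell_y|\le Nd^{1+\alpha}$ in $B_d(x)$. Hence
$|Du(x)-Du(y)|\le Nd^\alpha$. If $d\ge\delta/2$, the same bound follows from
$|Du|\le2(M+1)$ in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
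First let $u\in\cS$ be smooth. Fix $x_0\in\bar B_1$ and $t>0$. Put
$z_0=\Phi(x_0)$ and
$$
E=\{z\in B_r(z_0):\rho(z)<1/t\}.
$$
As before, $\int_{B_r(z_0)}\rho\ge\pi\delta^2$. By Proposition \ref{prop1}
applied to $\rho(z_0+r\,\cdot)$,
$$
|E|^{(\kappa+1)/2}\le N\int_E\rho\,dz\le Nt^{-1}|E| .
$$
Thus $|E|\le Nt^{-2/(\kappa-1)}$. By Lemma \ref{lem3} and \eqref{mass},
$$
|\{x\in B_\delta(x_0):D_1^2u(x)>t\}|\le\int_E\rho\,dz\le t^{-1}|E|
\le Nt^{-1-2/(\kappa-1)}=Nt^{-p}.
$$
The same estimate holds for $D_2^2u$ by rotation, and
$|D^2u|\le D_1^2u+D_2^2u$ by convexity. Covering $B_1$ by discs of radius
$\delta$, we obtain \eqref{weak} for smooth solutions.

In the general case, take $u_k$ from (c). Since $p>1$, the estimate just proved
shows that $D^2u_k$ is bounded in $L_q(B_1)$ for $1<q<p$, and that
\begin{equation}\label{lor}
\int_F|D^2u_k|\,dx\le N|F|^{1-1/p}
\end{equation}
for every measurable $F\subset B_1$. Hence $u\in W^2_q(B_1)$, and
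$D^2u_k\to D^2u$ weakly in $L_q(B_1)$. By lower semicontinuity, \eqref{lor}
holds for $u$. Taking $F=\{x\in B_1:|D^2u|>t\}$ gives \eqref{weak}.
\end{proof}

\section{Optimality of the exponents}\label{sec4}

In this section we show that neither theorem can be improved.

\begin{theorem}\label{thm3}
Let $0<\lambda<\Lambda$.
\begin{enumerate}
\item[(i)] There is a convex solution $u$ of \eqref{MA} in $\bR^2$ such that
$$
u(x^1,0)=c_1|x^1|^{1+\alpha},\qquad u(0,x^2)=c_2|x^2|^{1+1/\alpha}
$$
with $c_1,c_2>0$. In particular, $Du$ is not H\"older continuous near the
origin with any exponent larger than $\alpha$.
\item[(ii)] There is a convex solution $u$ of \eqref{MA} in $\bR^2$ which
equals $(\lambda\Lambda)^{1/4}|x|^2/2$ outside $Q=(0,1)^2$ and satisfies
$D^2u\notin L_p(Q)$.
\end{enumerate}
\end{theorem}

We again assume that $\lambda=\kappa^{-1}$ and $\Lambda=\kappa$.

\subsection{The H\"older exponent}
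We choose the coefficient $a$ for which equality holds in Lemma \ref{lem2}, and
reverse the change of variables.

\begin{proof}[Proof of Theorem \ref{thm3} (i)]
With the notation \eqref{beta} and \eqref{zeta}, let
$$
w=\Real\zeta^\beta\quad\text{if }|z^2|\le|z^1|,\qquad
w=-\Real\zeta^\beta\quad\text{if }|z^1|\le|z^2| .
$$
Since $\beta\varphi=\pi/2$, the function $w$ vanishes on the diagonals. It is
odd with respect to the reflections in them, and $\beta>2$. Therefore
$w\in C^{1,1}_{\rm loc}(\bR^2)$. The function
$R=\beta(\beta-1)\Real\zeta^\gamma$ is comparable to $|z|^\gamma$, and
\begin{equation}\label{hess}
(D_1^2w,D_2^2w)=
\begin{cases}
(\kappa R,-R)&\text{if }|z^2|<|z^1|,\\
(R,-\kappa R)&\text{if }|z^1|<|z^2|.
\end{cases}
\end{equation}
It follows that $\Psi(z)=(D_1w(z),z^2)$ is a homeomorphism of $\bR^2$ which
fixes the origin and is locally bi-Lipschitz away from it. Define
$$
u(x)=\max_{s\in\bR}\big(sx^1-w(s,x^2)\big).
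$$
The maximum is attained only at $s=z^1$, where $z=\Psi^{-1}(x)$. Thus
$u\in C^1(\bR^2)$ and $Du(x)=(z^1,-D_2w(z))$. In particular,
$u\in C^{1,1}_{\rm loc}(\bR^2\setminus\{0\})$. As in \eqref{leg}, we deduce
from \eqref{hess} that almost everywhere
$$
D_1^2u=\frac1{D_1^2w}>0,\qquad
\det D^2u=-\frac{D_2^2w}{D_1^2w}\in\{\kappa^{-1},\kappa\}.
$$
So $D^2u$ is positive definite almost everywhere. Hence $u$ is convex on every
line which misses the origin and, by continuity, in $\bR^2$.

Away from the origin, $D^2u$ is locally bounded and its determinant is bounded
below, so $u$ is locally uniformly convex there. Thus $Du$ is one-to-one. The
area formula gives $|\partial u(E)|=\int_E\det D^2u\,dx$ for any Borel set $E$;
the origin contributes nothing because $u$ is differentiable there. Therefore
$u$ satisfies \eqref{MA}.

Finally, $w(s,0)=\kappa^{\beta/2}|s|^\beta$, so $u(x^1,0)$ is a positive
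multiple of $|x^1|^{\beta/(\beta-1)}$. Since $w$ is even and convex in $z^1$,
we also have $u(0,x^2)=-w(0,x^2)=\kappa^{\beta/2}|x^2|^\beta$. It remains to
recall that $\beta=1+1/\alpha$.
\end{proof}

\subsection{The Sobolev exponent}
Let $\cU$ be the open set of positive definite symmetric $2\times2$ matrices
$A$ with $\kappa^{-1}<\det A<\kappa$. The following is the standard lamination
step; cf. \cite{Fa03,AFS08}.

\begin{lemma}\label{lem5}
Let $A^+,A^-\in\cU$ be diagonal matrices which differ in only one entry, and
let $A=\tau A^++(1-\tau)A^-$ with $\tau\in(0,1)$. For any bounded open set
$O\subset\bR^2$ and any $\vartheta\in(0,1)$, there is $\phi\in C_0^\infty(O)$
such that $A+D^2\phi\in\cU$ everywhere, and $A+D^2\phi$ equals $A^+$ and $A^-$
on open subsets of $O$ of measure at least $\vartheta\tau|O|$ and
$\vartheta(1-\tau)|O|$, respectively.
\end{lemma}

\begin{proof}
Write $A^+-A^-=b\,e_i\otimes e_i$. The determinant is affine on the segment
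$[A^-,A^+]$, so this segment is a compact subset of $\cU$. Consider the
$1$-periodic function which equals $1-\tau$ on $(0,\tau)$ and $-\tau$ on
$(\tau,1)$, and let $g$ be a mollification of it. Since $g$ has mean zero,
$g=h''$ for a smooth periodic function $h$. Take $\chi\in C_0^\infty(O)$ with
$0\le\chi\le1$ which equals $1$ on an open set $O'$, and put
$\phi=bn^{-2}\chi(x)h(nx^i)$. Then
$$
A+D^2\phi=A+b\chi(x)g(nx^i)\,e_i\otimes e_i+O(1/n),
$$
and the error term vanishes in $O'$. The sum of the first two terms lies on
$[A^-,A^+]$. It suffices to take the mollification parameter and
$|O\setminus O'|$ small, and then $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} (ii)]
Call $\phi\in C_0^\infty(Q)$ {\em admissible} if $I+D^2\phi\in\cU$ everywhere,
and let
$$
\Sigma=\sup\Big\{\int_Q(1+D_1^2\phi)^p\,dx:\ \phi\text{ is admissible}\Big\}.
$$

{\it Step 1.} We prove that $\Sigma=\infty$. Let $1<q<\sigma<\kappa$. For
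$j\ge0$, define
\begin{align*}
A_j&=\diag(q^j,q^{-j}),& A_j'&=\diag(q^{j+1},q^{-j}),\\
C_j&=\diag(q^j/\sigma,q^{-j}),& C_j'&=\diag(q^{j+1},\sigma q^{-j-1}).
\end{align*}
Their determinants are $1$, $q$,$1/\sigma$, and $\sigma$, so they belong to $\cU$. We have
$$
A_j=\tau A_j'+(1-\tau)C_j,\qquad A_j'=\tau'A_{j+1}+(1-\tau')C_j',
$$
where
$$
\tau=\frac{\sigma-1}{\sigma q-1},\qquad\tau'=\frac{\sigma-q}{\sigma-1},\qquad
m:=\tau\tau'=\frac{\sigma-q}{\sigma q-1}.
$$
In each of these two splittings the matrices differ in only one entry.

Fix $n\ge1$. Start with $|x|^2/2$, whose Hessian is $A_0$ in $Q$. For
$j=0,\dots,n-1$, apply Lemma \ref{lem5} in the open set where the Hessian has
been made equal to $A_j$, and then in the resulting open set where it equals
$A_j'$. The sets where the Hessian has been made equal to $C_j$ or $C_j'$ are
not changed later. The sum $\phi$ of all the perturbations is admissible. For
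each $j<n$, the matrix $I+D^2\phi$ is equal to $C_j$ or $C_j'$ on a set of
measure at least $\vartheta^{2n}m^j(1-m)$. These sets are disjoint, and on the
$j$th one $1+D_1^2\phi\ge q^j/\kappa$. Letting $\vartheta\to1$, then
$\sigma\to\kappa$, and then $n\to\infty$, we get
$$
\Sigma\ge\kappa^{-p}(1-m)\sum_{j=0}^\infty(mq^p)^j,\qquad
\text{where now }m=\frac{\kappa-q}{\kappa q-1}.
$$
As $q\searrow1$,
$$
1-m=\frac{(\kappa+1)(q-1)}{\kappa q-1}=p(q-1)+O\big((q-1)^2\big).
$$
Hence $mq^p\ge1-N(q-1)^2$, and $\Sigma\ge N^{-1}(q-1)^{-1}$ for all $q$ close
to $1$. Thus $\Sigma=\infty$.

{\it Step 2.} Choose disjoint squares $Q_k=x_k+r_kQ\subset Q$, $k\ge1$. By
Step 1, there are admissible functions $\phi_k$ such that
$r_k^2\int_Q(1+D_1^2\phi_k)^p\,dx\ge1$. Each function $|x|^2/2+\phi_k$ is
convex and equals $|x|^2/2$ outside $Q$, so the $\phi_k$ are uniformly bounded.
Therefore the series in
$$
u(x)=\frac{|x|^2}2+\sum_{k=1}^\infty r_k^2\,\phi_k\Big(\frac{x-x_k}{r_k}\Big)
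$$
converges uniformly. The partial sums are smooth, with Hessians in $\cU$. By
fact (b) of Section \ref{sec3}, $u$ is a convex solution of \eqref{MA}. Since
$\int_{Q_k}(D_1^2u)^p\,dx\ge1$ for every $k$, we have $D^2u\notin L_p(Q)$.
\end{proof}

\begin{remark}
Adding $\frac12\sum_{j\ge3}(x^j)^2$ to these examples shows that in any
dimension $d\ge3$ the optimal exponents for strictly convex solutions are at
most those in \eqref{exp}. We do not determine them. The proofs of Theorems
\ref{thm1} and \ref{thm2} use $d=2$ in an essential way, since only then is the
equation for the partial Legendre transform linear.
\end{remark}

\section{Applications}\label{sec5}

We first note that the inverse of the gradient map has the same regularity. Let
$u$ be a convex solution of \eqref{MA} in a convex open set
$\Omega\subset\bR^2$. By fact (a), $Du$ is a homeomorphism onto an open set. In
that set the Legendre transform $u^*$ satisfies $Du^*=(Du)^{-1}$ and
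$\Lambda^{-1}\le\det D^2u^*\le\lambda^{-1}$. The ratio of the bounds is
unchanged, so Theorem \ref{thm1} applies to $u^*$. Hence, for $x$ and $y$ in a
compact subset of $\Omega$,
$$
N^{-1}|x-y|^{1/\alpha}\le|Du(x)-Du(y)|\le N|x-y|^\alpha,
$$
where $N$ depends on $u$ and on the subset. The example in Theorem \ref{thm3}
(i) attains both exponents at the origin.

Our next application is to optimal transport for the quadratic cost.

\begin{corollary}\label{cor1}
Let $\Omega_0,\Omega_1\subset\bR^2$ be bounded open sets, with $\Omega_1$
convex. Let $g_i$ be a probability density on $\Omega_i$ with
$0<\lambda_i\le g_i\le\Lambda_i$, $i=0,1$. Define $\alpha$ and $p$ by
\eqref{exp} with
$$
\kappa=\sqrt{\frac{\Lambda_0\Lambda_1}{\lambda_0\lambda_1}}>1 .
$$
Then the optimal map $T$ from $g_0\,dx$ to $g_1\,dx$ satisfies
$T\in C^\alpha_{\rm loc}(\Omega_0)$ and
$DT\in L_{p,\infty,{\rm loc}}(\Omega_0)$. For each $\kappa$ both conclusions
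are optimal, even when $g_1$ is constant.
\end{corollary}

\begin{proof}
By \cite{Ca92}, $T=Du$, where $u$ is convex and satisfies
$\lambda_0/\Lambda_1\le\det D^2u\le\Lambda_0/\lambda_1$ in $\Omega_0$ in the
sense of Alexandrov. Thus Theorems \ref{thm1} and \ref{thm2} apply. For the
optimality, take either solution $u$ in Theorem \ref{thm3}. Its gradient is a
homeomorphism of $\bR^2$. Let $\Omega_1$ be a large disc,
$\Omega_0=(Du)^{-1}(\Omega_1)$, $g_1=1/|\Omega_1|$, and
$g_0=\det D^2u/|\Omega_1|$. Then $Du$ sends $g_0\,dx$ to $g_1\,dx$, and it is
optimal because $u$ is convex.
\end{proof}

Finally, we return to the setting of \cite{Al42}. For a closed convex surface
$S\subset\bR^3$ and a Borel set $F\subset S$, let $\omega(F)$ be the area of
the set of outer unit normals to the supporting planes at points of $F$.

\begin{corollary}\label{cor2}
Suppose that $\lambda\operatorname{Area}(F)\le\omega(F)\le
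\Lambda\operatorname{Area}(F)$ for every Borel set $F\subset S$. Then $S$ is of
class $C^{1,\alpha'}$ and $W^2_q$ for all $\alpha'\in(0,\alpha)$ and
$q\in[1,p)$.
\end{corollary}

\begin{proof}
Locally $S$ is the graph of a convex function $u$ with some Lipschitz constant
$s$. If $F$ is the part of the graph above a set $E$, then
$$
\omega(F)=\int_{\partial u(E)}(1+|\xi|^2)^{-3/2}\,d\xi,\qquad
\operatorname{Area}(F)=\int_E(1+|Du|^2)^{1/2}\,dx .
$$
Hence $\lambda\le\det D^2u\le(1+s^2)^2\Lambda$. By fact (a), $S$ is of class
$C^1$. We can therefore write $S$ near any point as a graph over its tangent
plane, with $s$ as small as we wish. Since the exponents in \eqref{exp} are
continuous in $\kappa$, the assertion follows from Theorems \ref{thm1} and
\ref{thm2}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem1}}

We slide paraboloids from below, as in \cite{Cab97,Sa07}, and then integrate
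with respect to their opening; compare \cite{NT26}. Let
$\varepsilon=2/(\kappa+1)\in(0,1)$. After dividing $G$ by $\eta$, we may assume
that $G\le4-|z|$ for $2\le|z|\le4$, and we have to show that
\begin{equation}\label{goal}
|\{LG\le-\tau\}|\le N\tau^{-\varepsilon}\qquad\text{for all }\tau>0 .
\end{equation}

For $z\in B_4$, let $\Theta(z)$ be the smallest number $t\ge1$ such that
$$
G(z')\ge G(z)+DG(z)\cdot(z'-z)-\frac t2|z'-z|^2\qquad
\text{for all }z'\in\bar B_4 .
$$
The function $\Theta$ is bounded and lower semicontinuous. Denote the
eigenvalues of $D^2G(z)$ by $-\theta(z)\le\mu(z)$. Since $LG\le0$ and the ratio
of the eigenvalues of $\diag(a,1)$ is at most $\kappa$, we have
\begin{equation}\label{eig}
0\le\theta\le\Theta,\qquad\mu\le\kappa\theta,\qquad LG\ge-(\kappa+1)\theta .
\end{equation}

{\em The contact sets.} Let $t>1$ and $|y|<4-2/t$. We claim that
$$
F(z)=G(z)+\frac t2|z-y|^2
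$$
does not attain its minimum over $\bar B_4$ on the boundary. Put $d=4-|y|$, so
that $F\ge td^2/2$ on $\partial B_4$. If $|y|\ge2$, then
$F(y)\le d<td^2/2$. If $|y|<2$, then at a point of $\partial B_2$ nearest to
$y$ we have $F\le2+t(d-2)^2/2<td^2/2$. This proves the claim.

At a minimum point $z\in B_4$ we have $y=z+DG(z)/t$ and $\Theta(z)\le t$. Thus
the image of $\{\Theta\le t\}$ under the map $z\mapsto z+DG(z)/t$ contains
$B_{4-2/t}$. By the area formula and \eqref{eig},
$$
|B_4|-\frac{16\pi}t\le\int_{\{\Theta\le t\}}\det\Big(I+\frac{D^2G}t\Big)\,dz
\le\int_{\{\Theta\le t\}}\Big(1-\frac\theta t\Big)
\Big(1+\frac{\kappa\theta}t\Big)\,dz .
$$
Equivalently,
\begin{equation}\label{contact}
|\{\Theta>t\}|\le\frac{16\pi}t+\int_{\{\Theta\le t\}}
\Big((\kappa-1)\frac\theta t-\kappa\frac{\theta^2}{t^2}\Big)\,dz .
\end{equation}

{\em Integration in $t$.} We have
$$
\frac{\varepsilon(\kappa-1)}{1-\varepsilon}=2,\qquad
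\frac{\varepsilon\kappa}{2-\varepsilon}=1 .
$$
Therefore, for $s>0$ with $s\ge\theta$,
$$
P_\theta(s):=\int_s^\infty\varepsilon t^{\varepsilon-1}
\Big((\kappa-1)\frac\theta t-\kappa\frac{\theta^2}{t^2}\Big)\,dt
=s^\varepsilon\Big(\frac{2\theta}s-\frac{\theta^2}{s^2}\Big)
\in[0,s^\varepsilon].
$$
Let $T>1$. We multiply \eqref{contact} by $\varepsilon t^{\varepsilon-1}$ and
integrate over $(1,T)$. By Fubini's theorem,
\begin{align*}
\int_{B_4}\big(\min\{\Theta,T\}^\varepsilon-1\big)\,dz
&\le\frac{16\pi\varepsilon}{1-\varepsilon}
+\int_{\{\Theta\le T\}}\big(P_\theta(\Theta)-P_\theta(T)\big)\,dz\\
&\le\frac{16\pi\varepsilon}{1-\varepsilon}
+\int_{\{\Theta\le T\}}\Theta^\varepsilon\,dz .
\end{align*}
The integrals of $\Theta^\varepsilon$ over $\{\Theta\le T\}$ cancel, and we are
left with
$$
T^\varepsilon|\{\Theta>T\}|\le|B_4|+\frac{16\pi\varepsilon}{1-\varepsilon}.
$$
By \eqref{eig}, $\Theta\ge\tau/(\kappa+1)$ on the set $\{LG\le-\tau\}$. Taking
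$T=\tau/(2\kappa+2)$ gives \eqref{goal} for $\tau>2\kappa+2$. For smaller
$\tau$, \eqref{goal} is trivial. The lemma is proved.

\end{document}
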